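\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\oP}{o_{\PP}}
\newcommand{\OP}{O_{\PP}}
\DeclareMathOperator{\diag}{diag}

\title{Diffusion limit for long waves in a random\\ Fermi--Pasta--Ulam--Tsingou chain}
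\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract}
We determine the long wave limit of an anharmonic chain with independent random masses and springs. Up to a Brownian shift, small long waves converge to solutions of the viscous Burgers equation when the disorder is fixed, and of the Korteweg--de Vries--Burgers equation when it is critically weak. The dynamics is Hamiltonian, and the viscosity comes from backscattering alone. The data only need finite energy, and the masses may be unbounded with finite variance. The proof conjugates the chain by the exponential of the primitive of the noise, after which the scattered waves of distinct frequencies become asymptotically independent and centered.

\tableofcontents

\section{Introduction}

This paper concerns the propagation of long waves in the Fermi--Pasta--Ulam--Tsingou (FPUT) chain
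\begin{equation}\label{eq:chain}
\dot r_j=p_{j+1}-p_j,\qquad m_j\dot p_j=V_j'(r_j)-V_{j-1}'(r_{j-1}),\qquad j\in\Z,
\end{equation}
when the masses $m_j$ and the potentials $V_j$ are random. Here $p_j$ is the velocity of the $j$-th particle and $r_j$ is the elongation of the $j$-th spring. The energy $\sum_j\frac12m_jp_j^2+V_j(r_j)$ is conserved.

The ordered case is well understood. Waves of length $\eps^{-1}$ and amplitude $\eps^2$ follow two Korteweg--de Vries (KdV) equations during a time $\eps^{-3}$. This picture goes back to Zabusky and Kruskal \cite{ZK}. It was proved in \cite{SW,BP} and extended to periodic coefficients in \cite{GMWZ}.

For independent random coefficients, McGinnis and Wright \cite{MW1} proved convergence of the linear chain to the wave equation on times $\eps^{-1}$. In \cite{MW2} they justified the KdV approximation for random masses that are second differences of an independent sequence. This transparency condition suppresses the backscattering of long waves, and it excludes independent masses. For independent coefficients, waves lose energy to a scattered tail. The attenuation of solitary waves has been computed by perturbation expansions and observed numerically \cite{GA,HMWW}. To our knowledge, no nonlinear limit equation has been justified in this case.

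The theory of waves in layered media indicates what the limit should be. A linear pulse is randomly delayed and deterministically broadened \cite{OA,CF,FGPS}. For continuous models of water waves over a random bottom, Fouque, Garnier and Nachbin \cite{FGN} derived a viscous Burgers equation for the front, and Garnier, Mu\~noz Grajales and Nachbin \cite{GMN} derived its dispersive counterpart. These are the closest predictions of our result. They rest on truncated expansions of the nonlinear equations. The obstacle to a proof is that the multiply scattered field, called the coda, carries a fixed fraction of the energy. It cannot be put in the error term of an energy estimate.

Our main result, Theorem~\ref{thm:main}, shows that the two fronts of \eqref{eq:chain} converge, up to Brownian shifts, to solutions of
\begin{equation}\label{eq:limit}
\partial_XA=\frac\beta2\,\partial_\theta(A^2)+\nu\,\partial_\theta^2A+\frac\mu{24}\,\partial_\theta^3A,\qquad \nu>0.
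\end{equation}
For a fixed law of the coefficients, the nonlinear regime has amplitude $\eps$ and time scale $\eps^{-2}$, and $\mu=0$. Thus the long wave equation of a disordered chain is the Burgers equation and not the KdV equation. When the variance of the coefficients is of order $\eps$, the three terms of \eqref{eq:limit} appear together in the KdV scaling. Corollary~\ref{cor:shock} obtains from \eqref{eq:chain} the entropy solutions of the inviscid Burgers equation, including after shocks have formed.

The treatment of unbounded masses comes from the work of Rakotonirina-Ricquebourg \cite{RR} on a linear kinetic equation with a fast unbounded potential. There, the singular random term is absorbed in a weight $e^{2\zeta^\eps}$, where $\zeta^\eps$ is the primitive of the noise. The estimates are pathwise and hold until $\zeta^\eps$ reaches a level $\Lambda$ or the noise reaches a negative power of $\eps$. The limit is then taken jointly with $\zeta^\eps$. We apply the two stopping rules with the lattice site in the role of time. At frequency $\lambda$ we use a similar weight $e^{i\lambda\zeta^\eps}$, which is the travel time correction of the linear theory \cite{CF,FGPS}. Diffusion limits of transfer matrices \cite{FGPS,KVV} and the relative energy method \cite{Daf} are classical as well. What is new is a uniform bound on the whole coda generated by a nonlinear front, and the use of this coda as part of the approximate solution.

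Section~\ref{sec:main} contains the assumptions and the statements. Section~\ref{sec:prelim} gathers the pathwise estimates and states the linear result, Proposition~\ref{prop:linear}. This proposition is proved in Sections~\ref{sec:transfer}, \ref{sec:limitdyn} and~\ref{sec:uniform}. Section~\ref{sec:nonlinear} treats the nonlinear chain.

\section{Assumptions and main result}\label{sec:main}

\subsection{Random coefficients and scales}

The small parameter $\eps$ is the inverse wavelength. The strength $\sigma\in(0,1]$ of the disorder and the amplitude $\alpha>0$ may depend on $\eps$.

\begin{assumption}\label{hyp:law}
The sequences $(m_j)_{j\in\Z}$ and $(V_j)_{j\in\Z}$ are i.i.d.\ and independent of each other, with
\[
m_j=1+\sigma\xi_{2j},\qquad V_j''(0)^{-1}=1+\sigma\xi_{2j+1}.
\]
The laws of $\xi_0$ and $\xi_1$ are centered and do not depend on $\eps$, and
\[
\nu:=\tfrac18\big(\E\xi_0^2+\E\xi_1^2\big)\in(0,\infty).
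\]
\end{assumption}

\begin{assumption}\label{hyp:bounds}
There is a constant $C_0\ge1$ such that, almost surely, $m_j\ge C_0^{-1}$, $V_j\in C^4(\R)$, $V_j(0)=V_j'(0)=0$, $C_0^{-1}\le V_j''\le C_0$ and $|V_j'''|+|V_j''''|\le C_0$.
\end{assumption}

\begin{assumption}\label{hyp:scales}
Let $\delta:=\sigma^2\eps^2$. We have $\alpha=O(\delta/\eps)$, and the following finite limits exist:
\[
\mu:=\lim_{\eps\to0}\frac{\eps^3}{\delta},\qquad \beta:=\lim_{\eps\to0}\E\beta_0,\qquad\text{where}\quad \beta_j:=\frac{\alpha\eps}{\delta}\,\frac{V_j'''(0)}{2V_j''(0)^3}.
\]
\end{assumption}

The two main examples are $(\sigma,\alpha,\delta)=(1,\eps,\eps^2)$, for which $\mu=0$, and $(\sigma,\alpha,\delta)=(\eps^{1/2},\eps^2,\eps^3)$, for which $\mu=1$. In all cases $\delta/\eps\to0$.

For $X\ge0$ and $x\in\R$, define the rescaled stress and velocity by
\[
S^\eps(X,x)=\alpha^{-1}V_j'\big(r_j(X/\delta)\big),\qquad P^\eps(X,x)=\alpha^{-1}p_j(X/\delta),\qquad j=\lfloor x/\eps\rfloor .
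\]

\begin{assumption}\label{hyp:data}
The functions $S^\eps(0,\cdot)$ and $P^\eps(0,\cdot)$ are deterministic and converge in $L^2(\R)$ to some $S_0$ and $P_0$.
\end{assumption}

The initial energy is almost surely finite. Since the vector field of \eqref{eq:chain} is Lipschitz continuous on the energy space, there is a unique global solution.

\begin{remark}
The mean energy is $O(\alpha^2/\eps)=O(\eps)$. Hence, with probability tending to one, all the $r_j(t)$ stay in any given neighborhood of $0$. Only the behavior of $V_j$ near $0$ matters, so the cubic FPUT and Toda potentials are covered.
\end{remark}

\subsection{Main result}

Define the primitives of the noise in the two directions by
\[
\zeta^\eps_\pm(X)=\frac{\sqrt\delta}2\sum_{0\le n<2X/\delta}\xi_{\pm n}.
\]
By Donsker's theorem, they converge in distribution to two independent Brownian motions of variance $2\nu X$. Let $\|h\|_{\rm ul}=\sup_{y\in\R}\|h\|_{L^2(y,y+1)}$.

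\begin{theorem}\label{thm:main}
Let Assumptions~\ref{hyp:law}--\ref{hyp:data} hold. Let $A^\pm$ be the solutions of \eqref{eq:limit} with initial data $A_0^\pm(\theta)=\frac12(S_0\mp P_0)(\mp\theta)$. Then, for every $T>0$ and for both signs,
\begin{equation}\label{eq:main}
\sup_{0\le X\le T}\Big\|x\mapsto\tfrac12(S^\eps\mp P^\eps)(X,x)-A^\pm\Big(X,\frac{\eps X}\delta\mp x-\zeta^\eps_\pm(X)\Big)\Big\|_{\rm ul}\xrightarrow[\eps\to0]{}0
\end{equation}
in probability.
\end{theorem}

The norm $\|A^\pm(X)\|_{L^2}$ decreases although the chain conserves its energy. The missing energy is in the coda, which is spread too thinly to be seen by $\|\cdot\|_{\rm ul}$. The viscosity agrees with the low frequency Lyapunov exponent $\nu\sigma^2\omega^2$ of the harmonic chain \cite{MI}.

\begin{remark}
Take a fixed law of the coefficients and the KdV amplitude $\alpha=\eps^2$. Then $\beta=\mu=0$, and the profile solves the heat equation on the time scale $\eps^{-2}$. On that scale the KdV equation predicts a rigid translation. The KdV approximation therefore fails for every fixed disorder satisfying Assumptions~\ref{hyp:law} and~\ref{hyp:bounds}.
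\end{remark}

\begin{corollary}\label{cor:shock}
Let Assumptions~\ref{hyp:law} and~\ref{hyp:bounds} hold, with $\sigma=1$ and a law that does not depend on $\eps$. Let $\beta=\E[V_0'''(0)/(2V_0''(0)^3)]$, $S_0,P_0\in C^1_c(\R)$ and $T>0$. There is a family $R_\eps\to\infty$ with the following property. Set $\alpha=\eps R_\eps$, $\delta=\eps^2R_\eps$ and $(V_j'(r_j),p_j)(0)=\alpha(S_0,P_0)(\eps j)$. Then \eqref{eq:main} holds with $\zeta^\eps_\pm$ replaced by $0$, and with $A^\pm$ the entropy solutions of $\partial_XA=\frac\beta2\partial_\theta(A^2)$ starting from $A_0^\pm$.
\end{corollary}

Our proofs give no rate of convergence, and in particular no explicit $R_\eps$.

\subsection{Strategy of the proof of Theorem~\ref{thm:main}}

Set $w_n=1+\sigma\xi_n$, $\gamma_{2j}=0$ and $\gamma_{2j+1}=\beta_j$. In the variables $u_{2j}=-p_j/\alpha$ and $u_{2j+1}=V_j'(r_j)/\alpha$, the chain reads
\begin{equation}\label{eq:lin}
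w_n\dot u_n+u_{n+1}-u_{n-1}=f_n,\qquad n\in\Z,
\end{equation}
with $f_n=\frac\delta\eps\gamma_n\partial_t(u_n^2)$ up to cubic terms.

We evaluate this source on the expected front and solve the linear equation \eqref{eq:lin} exactly. The resulting function contains all orders of scattering. We show that it equals the front plus a coda which is small in $\ell^\infty$, although not in $\ell^2$. This is enough to make the quadratic terms involving the coda negligible, and a relative energy estimate concludes.

To bound the coda, we take the Fourier transform in time. The amplitudes at two different frequencies are correlated, because both feel the primitive of the noise. The source is also random, since it travels with the front. Conjugation by the exponential of the primitive removes both effects. In the limit, the conjugated amplitudes of the coda are centered, and they are independent for distinct frequencies. Hence the $L^4$ norm in time of the coda tends to zero. As the coda is essentially band-limited, so does its supremum.

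\section{Preliminary results}\label{sec:prelim}

From now on $T$ is fixed. The letter $C$ denotes deterministic constants independent of $\eps$. We write $\oP(1)$ for a quantity tending to zero in probability and $\OP(1)$ for a tight one.

\subsection{Properties of the limiting equation}

\begin{lemma}\label{lem:pde}
For $A_0\in H^2(\R)$, equation \eqref{eq:limit} has a unique solution in $C([0,T];H^2)\cap L^2(0,T;H^3)$. If the data of two such solutions $A$ and $\bar A$ lie in a fixed bounded subset of $L^2$, then
\[
\int_0^T\|\partial_\theta A\|_{L^\infty}\,dX\le C,\qquad \sup_{X\le T}\|A-\bar A\|_{L^2}\le C\|A_0-\bar A_0\|_{L^2}.
\]
The flow thus extends continuously to $L^2$, and this defines the solution for $A_0\in L^2$.
\end{lemma}

\begin{proof}
The linear semigroup gains one derivative at the cost of a factor $X^{-1/2}$, so a local solution exists by contraction. Let $y_l=\|\partial_\theta^lA\|_{L^2}^2$. Energy estimates give
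\[
y_0'+2\nu y_1=0,\qquad y_l'+\nu y_{l+1}\le C\|A\|_{L^\infty}^2\,y_l\quad(l=1,2).
\]
As $\|A\|_{L^\infty}^2\le y_0+y_1$ is integrable, the solution is global. Gronwall's lemma applied to $Xy_1$ and then to $X^2y_2$ bounds these quantities in terms of $y_0(0)$. Hence $\|\partial_\theta A\|_{L^\infty}\le(y_1y_2)^{1/4}\le CX^{-3/4}$. Finally,
\[
\tfrac d{dX}\|A-\bar A\|_{L^2}^2\le C\big(\|\partial_\theta A\|_{L^\infty}+\|\partial_\theta\bar A\|_{L^\infty}\big)\|A-\bar A\|_{L^2}^2.\qedhere
\]
\end{proof}

\subsection{Behavior of the primitive of the noise}

Define the travel time by $\tau_0=0$ and $\tau_{n+1}-\tau_n=w_n/2$, and set
\[
X_n=\frac{\delta n}2,\qquad \zeta_n=\eps\Big(\tau_n-\frac n2\Big),\qquad \theta_n^\pm(t)=\eps\Big(t\mp\frac n2\Big)-\zeta^\eps_\pm(\delta t).
\]
Thus $\zeta_{n+1}-\zeta_n=\sqrt\delta\,\xi_n/2$. Let $L>T$ be a constant, to be fixed in Section~\ref{sec:reduction} in terms of $T$ and $C_0$, and let $J=\lfloor2L/\delta\rfloor$. The two stopping rules of \cite{RR} correspond to the events
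\[
\Omega_\Lambda=\Big\{\max_{|n|\le J}|\zeta_n|\le\Lambda\Big\},\qquad \Omega_*=\Big\{\max_{|n|\le J}|\xi_n|\le\delta^{-1/2}\Big\}.
\]
Kolmogorov's inequality gives $\PP(\Omega_\Lambda^c)\le C\Lambda^{-2}$. Since the $\xi_n$ are square integrable, a union bound gives $\PP(\Omega_*^c)\to0$. We write $X_n^+=\max(X_n,0)$.

\begin{lemma}\label{lem:loc}
If $H\in C([0,L];C_0(\R))$, then
\[
\sup_{0\le t\le T/\delta}\ \max_{|n|\le J}\big|H\big(X_n^+,\eps(t-\tau_n)\big)-H\big(\delta t,\theta^+_n(t)\big)\big|=\oP(1).
\]
\end{lemma}

\begin{proof}
We work on $\Omega_\Lambda$. If $|\eps(t-n/2)|\ge\Lambda+R$, both terms are bounded by $\sup_{X}\sup_{|\theta|\ge R}|H|$, which is small for large $R$. Otherwise $|X_n-\delta t|\le(\Lambda+R)\delta/\eps\to0$. Then $\zeta_n-\zeta^\eps_+(\delta t)=\oP(1)$ uniformly, by Donsker's theorem, and we use the uniform continuity of $H$.
\end{proof}

\subsection{Pathwise estimates for the linear chain}\label{sec:linear}

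Let $G\in C_c^\infty(\R)$ and $F\in C_c^\infty((0,T)\times\R)$ be supported in $|\theta|<K$, and extend $F$ by zero. Let $\psi\in C_c^\infty(-K-2,-K-1)$ have integral one. Let $u$ be the solution of \eqref{eq:lin} on $t\in\R$ which vanishes for large negative $t$, with source
\begin{equation}\label{eq:source}
f_n(t)=\eps\,\psi\Big(\frac{\eps n}2\Big)\,G\Big(\eps\Big(t-\frac n2\Big)\Big)+\delta\,\gamma_n\,F\big(X_n,\eps(t-\tau_n)\big).
\end{equation}
The first term launches the pulse $G$ and vanishes for $t\ge0$. The second one will model the nonlinearity. Let $\tilde A$ solve
\begin{equation}\label{eq:linlimit}
\partial_X\tilde A=\frac\beta2F+\nu\,\partial_\theta^2\tilde A+\frac\mu{24}\,\partial_\theta^3\tilde A,\qquad\tilde A(0)=G .
\end{equation}

\begin{proposition}\label{prop:linear}
For $l=0,1$, we have
\[
\sup_{0\le t\le T/\delta}\ \sup_{n\in\Z}\big|\eps^{-l}\partial_t^lu_n(t)-\partial_\theta^l\tilde A\big(\delta t,\theta_n^+(t)\big)\big|=\oP(1).
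\]
\end{proposition}

The function $\dot u/\eps$ solves the same problem with $(\partial_\theta G,\partial_\theta F)$ in place of $(G,F)$. It is therefore enough to treat $l=0$. We start with estimates that depend on the size of the masses only through $\Lambda$.

\begin{lemma}\label{lem:pathwise}
\begin{enumerate}
\item[(a)] We have $|u_n(t)|+|\dot u_n(t)|\le\exp(C_1\max(t,0)+C/\eps-|n|)$, where $C_1$ depends only on $C_0$.
\item[(b)] On $\Omega_\Lambda$, we have $\sup_{t\in\R}\sum_nw_n|\partial_t^lu_n(t)|^2\le C_\Lambda\eps^{2l-1}$ for $l\le2$.
\item[(c)] If $w_n$ is replaced by $1$ for $n\notin[-J,J)$, then (a) and (b) still hold, and on $\Omega_\Lambda$ we have $\sup_{t,n}|\dot u_n(t)|\le C_\Lambda\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operator $u\mapsto((u_{n+1}-u_{n-1})/w_n)_n$ is bounded by $2eC_0$ for the norm $\sup_ne^{|n|}|u_n|$. The source is bounded and vanishes for $t\le-C/\eps$. Since $\tau_{n+1}-\tau_n\ge1/(2C_0)$, it is supported in $|n|\le2C_0\max(t,0)+C/\eps$. Duhamel's formula gives the claim.

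(b) The spatial operator in \eqref{eq:lin} is antisymmetric, so
\[
\Big(\sum_nw_n|\partial_t^lu_n(t)|^2\Big)^{1/2}\le C\int_\R\|\partial_t^lf(s)\|_{\ell^2}\,ds .
\]
At a given time, each term of \eqref{eq:source} is supported on at most $C/\eps$ sites. The first has size $C\eps$ and lasts a time $C/\eps$. The second has size $C\delta$ and, on $\Omega_\Lambda$, lasts a time $C_\Lambda/\delta$. Each time derivative brings a factor $\eps$.

(c) The proofs of (a) and (b) are unchanged. Let $I$ be a set of $\lceil2/\eps\rceil$ consecutive sites. By the definition of $\zeta_n$, we have $\sum_Iw_n\le C_\Lambda/\eps$ on $\Omega_\Lambda$. By \eqref{eq:lin}, the values of $\dot u$ at two sites of $I$ of equal parity differ by at most
\[
\sum_I\big(w_n|\ddot u_n|+|\dot f_n|\big)\le\Big(\sum_Iw_n\Big)^{1/2}\Big(\sum_nw_n\ddot u_n^2\Big)^{1/2}+C\eps\le C_\Lambda\eps .
\]
By (b), each parity class of $I$ contains a site where $|\dot u_n|\le C_\Lambda\eps$.
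\end{proof}

\section{Transfer matrices and their diffusion limit}\label{sec:transfer}

\subsection{Reduction to a slab}\label{sec:reduction}

Let $\bar w_n=w_n$ for $-J\le n<J$ and $\bar w_n=1$ otherwise, and let $\bar u$ be the corresponding solution. Then $u-\bar u$ solves \eqref{eq:lin} with source $(\bar w_n-w_n)\partial_t\bar u_n$, and $|\bar w_n-w_n|\le(C_0+1)w_n$. By Lemma~\ref{lem:pathwise} and Gronwall's lemma in $\ell^\infty$,
\[
\sup_{t\le T/\delta}\Big(\sup_n|u_n-\bar u_n|+\sup_{|n|\ge J}|u_n|\Big)\le\exp\big(C_2T/\delta+C/\eps-J\big),
\]
where $C_2$ depends only on $C_0$. We fix $L=(C_2+1)T$, so that this bound tends to zero. For $|n|\ge J$ and $0\le t\le T/\delta$, we also have $|\theta_n^+(t)|\to\infty$ uniformly, in probability.

In the proof of Proposition~\ref{prop:linear}, we may thus assume that $\xi_n=0$ outside $[-J,J)$ and consider only $|n|\le J$. We also replace $\xi_n$ by $0$ whenever $|\xi_n|>\delta^{-1/2}$, which changes nothing on $\Omega_*$. The increments of $\zeta$ are still independent and satisfy
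\begin{equation}\label{eq:incr}
|\zeta_{n+1}-\zeta_n|\le1,\qquad|\E(\zeta_{n+1}-\zeta_n)|+\E|\zeta_{n+1}-\zeta_n|^2\le C\delta .
\end{equation}

\subsection{Amplitudes of the coda}

We use the Fourier transforms $\hat u_n(\omega)=\int e^{i\omega t}u_n\,dt$ and $\hat G(\lambda)=\int e^{i\lambda\theta}G\,d\theta$. Write $\omega=\eps\lambda=2\sin k$, with $k$ near $0$. When $\xi=0$ and $f=0$, the solutions at frequency $\omega$ are spanned by $e^{ikn}$ and $(-1)^ne^{-ikn}$. Define $Y_n=(a_n,b_n)^{\mathsf T}$ by
\[
\eps\hat u_l=a_ne^{ikl}+b_n(-1)^le^{-ikl}\qquad\text{for }l=n-1\text{ and }l=n .
\]
Let $\eta_n=(-1)^ne^{2ikn}$, $\varphi_n=(k-\eps\lambda/2)n$ and $\lambda_\eps=2\eps^{-1}\tan k$. Variation of constants in $\hat u_{n+1}-\hat u_{n-1}-i\omega\hat u_n=i\omega\sigma\xi_n\hat u_n+\hat f_n$ gives
\begin{equation}\label{eq:rec}
Y_{n+1}=T_nY_n+g_n\begin{pmatrix}1\\-\eta_n\end{pmatrix},\qquad T_n=I+i\lambda_\eps(\zeta_{n+1}-\zeta_n)\begin{pmatrix}1&\eta_n^{-1}\\-\eta_n&-1\end{pmatrix},
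\end{equation}
where
\[
g_n=\frac{e^{-i\varphi_n}}{2\cos k}\Big(\eps\psi(\eps n/2)\hat G(\lambda)+\delta\gamma_ne^{i\lambda\zeta_n}\hat F(X_n,\lambda)\Big).
\]
For fixed $\lambda$, we have $\lambda_\eps\to\lambda$ and $\varphi_n-\mu\lambda^3X_n/24\to0$ uniformly in $|n|\le J$.

Let $M_{-J}=I$ and $M_{n+1}=T_nM_n$. For real $k$, these matrices belong to $SU(1,1)$. Every $M$ in this group satisfies
\begin{equation}\label{eq:su}
\det M=1,\qquad|M^{-1}|=|M|,\qquad|M_{22}|^2=1+|M_{12}|^2=1+|M_{21}|^2 .
\end{equation}

The function $u$ is bounded in $\ell^2$ and vanishes in the far past. For $\operatorname{Im}\omega>0$, we thus have $\hat u(\omega)\in\ell^2$, which forces $a_{-J}=b_J=0$. Let $(\be_1,\be_2)$ be the canonical basis of $\mathbb C^2$. Solving \eqref{eq:rec}, we get
\begin{equation}\label{eq:Y}
Y_n=M_n\Big(Z_n-\frac{(M_JZ_J)_2}{(M_J)_{22}}\,\be_2\Big),\qquad Z_n=\sum_{-J\le l<n}g_l\,M_{l+1}^{-1}\begin{pmatrix}1\\-\eta_l\end{pmatrix}.
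\end{equation}
By \eqref{eq:su}, this expression is continuous up to the real interval $|\omega|<1$. On that interval, it therefore gives the Fourier transform of the tempered distribution $u_n$. From now on $\lambda$ is real.

Let $\Psi_n=\frac\eps2\sum_{l<n}\psi(\eps l/2)$. We remove the phase $e^{\pm i\lambda\zeta_n}$ and subtract the expected front. This defines $c_n(\lambda)=(c^1_n,c^2_n)$ by
\[
c_n^1=e^{i\varphi_n-i\lambda\zeta_n}a_n-\Psi_n\hat{\tilde A}(X_n^+,\lambda),\qquad c_n^2=e^{-i\varphi_n+i\lambda\zeta_n}b_n,
\]
so that
\begin{equation}\label{eq:decomp}
\eps\hat u_n=e^{i\lambda\eps\tau_n}\big(\Psi_n\hat{\tilde A}(X_n^+,\lambda)+c_n^1\big)+(-1)^ne^{-i\lambda\eps\tau_n}c_n^2 .
\end{equation}

\begin{lemma}\label{lem:moments}
For all $N$ and $q\ge2$, we have $\sup_{|\lambda|\le N}\E\max_{|n|\le J}|c_n(\lambda)|^q\le C$ for small $\eps$.
\end{lemma}

\begin{proof}
Use the Euclidean norm on matrices. A second order Taylor expansion and \eqref{eq:incr} give $\E|M_{n+1}|^q\le(1+C\delta)\E|M_n|^q$, so $\max_n\E|M_n|^q\le C$. Moreover, $M_n$ is the sum of a martingale and of a drift bounded by $C\delta\sum_l|M_l|$. Doob's inequality yields $\E\max_n|M_n|^q\le C$. Since $\sum_l|g_l|\le C$, formulas \eqref{eq:su} and \eqref{eq:Y} give $|Y_n|\le C\max_l|M_l|^3$.
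\end{proof}

\subsection{Joint convergence at several frequencies}

We view a sequence indexed by $n$ as a function of $X=X_n$, by linear interpolation.

\begin{proposition}\label{prop:indep}
Let $\lambda_1,\dots,\lambda_4$ be nonzero, with distinct absolute values. The processes $c_\cdot(\lambda_1),\dots,c_\cdot(\lambda_4)$ converge jointly in distribution in $C([-L,L])$. Their limits are independent and centered.
\end{proposition}

We prove the convergence here. The properties of the limit are established in Section~\ref{sec:limitdyn}.

\paragraph{Convergence of the transfer matrices.}
Since $\PP(\Omega_*)\to1$, we may use the untruncated, centered variables $\xi_n$ in this step. For each $\lambda_i$, set $B^i_n=\sum_{-J\le l<n}\eta^i_l(\zeta_{l+1}-\zeta_l)$. The processes $\zeta_n-\zeta_{-J}$ and $B^i_n$ have independent increments satisfying Lindeberg's condition. Their covariances are sums of the form $\frac\delta4\sum_l\varpi_l\,\E\xi_l^2$, where $\varpi_l$ is $1$, $\eta_l^i$, $\eta_l^i\eta_l^{i'}$ or $\eta_l^i\overline{\eta_l^{i'}}$.

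If $\varpi\equiv1$, the sum tends to $2\nu(X+L)$. Otherwise its even and odd parts are geometric sums whose ratio is at distance at least $\eps/C$ from $1$, so the sum is $O(\delta/\eps)$. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, $(\zeta,B^1,\dots,B^4)$ converges to a family of independent Brownian motions, denoted by the same letters. The process $\zeta$ is real with $\zeta(0)=0$, the $B^i$ are complex, and
\[
d\langle\zeta,\zeta\rangle=d\langle B^i,\overline{B^i}\rangle=2\nu\,dX,\qquad d\langle B^i,B^i\rangle=0 .
\]

We now use \cite[Theorem 5.4]{KP}: if martingales with uniformly bounded expected quadratic variation converge in distribution, then the solutions of a linear equation driven by them converge jointly with them. Hence, jointly with $\zeta$ and for the four frequencies, $M_n$ converges to the $SU(1,1)$-valued solution of the It\^o equation
\begin{equation}\label{eq:sde}
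dM=i\lambda\begin{pmatrix}d\zeta&d\bar B\\-dB&-d\zeta\end{pmatrix}M,\qquad M(-L)=I,
\end{equation}
where $(\lambda,B)=(\lambda_i,B^i)$.

\paragraph{Convergence of the sources.}
By Kolmogorov's inequality and the same geometric sums, we have, uniformly in $0\le n\le J$,
\[
\delta\sum_{0\le l<n}\gamma_l=\beta X_n+\oP(1),\qquad\delta\sum_{0\le l<n}\gamma_l\eta_l=\oP(1).
\]
By Skorokhod's representation theorem, we may assume that these convergences and those of $\zeta$ and $M$ hold almost surely and uniformly. The measures above have bounded total variation, and the limits $\zeta$ and $M$ are continuous. Approximating the latter by step functions, we can pass to the limit in the part of $Z_n$ that contains $F$.

In the part that contains $G$, we have $|l|\le C/\eps$, so $M_{l+1}\to M(0)$ and $\varphi_l\to0$. Summation by parts gives $\sum_{l<n}\eps\psi(\eps l/2)\eta_l=O(\eps)$, because the partial sums of $\eta_l$ are bounded. This part is thus $\Psi_n\hat G(\lambda)M(0)^{-1}\be_1+o(1)$.

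Introduce the weight $D$, the conjugated propagator $\cM$ and a deterministic measure $\pi$:
\begin{gather*}
D(X)=\diag\big(e^{i\lambda\zeta(X)},e^{-i\lambda\zeta(X)}\big),\qquad\cM(X,X')=D(X)^{-1}M(X)M(X')^{-1}D(X'),\\
\pi(dX')=\hat G(\lambda)\,\mathrm{Dirac}_0(dX')+\frac\beta2e^{-i\mu\lambda^3X'/24}\hat F(X',\lambda)\,dX'.
\end{gather*}
For $X\ne0$, the limit of $Z_n$ is $\int_{X'\le X}M(X')^{-1}D(X')\be_1\,\pi(dX')$. By \eqref{eq:Y}, the limit of $c_n$ is
\begin{equation}\label{eq:c}
c(X)=\diag\big(e^{i\mu\lambda^3X/24},e^{-i\mu\lambda^3X/24}\big)\int\Gamma(X,X')\,\pi(dX')-\one_{X\ge0}\,\hat{\tilde A}(X,\lambda)\,\be_1,
\end{equation}
where
\begin{equation}\label{eq:Gamma}
\Gamma(X,X')=\one_{X\ge X'}\,\cM(X,X')\be_1-\frac{\cM_{21}(L,X')}{\cM_{22}(L,-L)}\,\cM(X,-L)\be_2 .
\end{equation}
Near $X=0$, the term $\Psi_n\hat G\be_1$ in $Y_n$ is canceled by the term subtracted in the definition of $c_n^1$. The convergence is therefore uniform on $[-L,L]$, and $c$ is continuous.

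\section{Dynamics associated with the limiting transfer matrices}\label{sec:limitdyn}

\begin{lemma}\label{lem:gauge}
There are independent complex Brownian motions $\tilde B^1,\dots,\tilde B^4$, distributed as the $B^i$, such that for $(\lambda,\tilde B)=(\lambda_i,\tilde B^i)$ and $X\ge X'$,
\begin{equation}\label{eq:gauged}
d_X\cM=\nu\lambda^2\cM\,dX+i\lambda\begin{pmatrix}0&d\overline{\tilde B}\\-d\tilde B&0\end{pmatrix}\cM,\qquad\cM(X',X')=I .
\end{equation}
In particular, the four limits \eqref{eq:c} are independent.
\end{lemma}

\begin{proof}
First define $D$ with the adapted process $\zeta-\zeta(-L)$. It\^o's formula cancels the terms in $d\zeta$ of \eqref{eq:sde}. The second derivative of $D^{-1}$ contributes the drift $-\nu\lambda^2$, and the cross variation contributes $2\nu\lambda^2$. We get \eqref{eq:gauged} with $d\tilde B=e^{2i\lambda(\zeta-\zeta(-L))}dB$. By L\'evy's characterization, the $\tilde B^i$ are Brownian motions, independent of each other and of $\zeta$.

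Restoring $\zeta(-L)$ conjugates $\cM$ by a constant diagonal matrix. This amounts to multiplying $\tilde B^i$ by $e^{2i\lambda_i\zeta(-L)}$, which preserves the joint law. Finally, $\pi$ is deterministic, so \eqref{eq:c} is a function of $\tilde B^i$ alone.
\end{proof}

\begin{lemma}\label{lem:mean}
We have $\E\,\Gamma(X,X')=\one_{X\ge X'}\,e^{-\nu\lambda^2(X-X')}\,\be_1$.
\end{lemma}

\begin{proof}
By \eqref{eq:su} and \eqref{eq:gauged}, $\Gamma$ has bounded moments of all orders. Multiplying $d\tilde B$ by $e^{i\vartheta}$ on an interval preserves its law. It multiplies the entries $\cM_{21}$ and $\cM_{12}$ of the propagator of that interval by $e^{i\vartheta}$ and $e^{-i\vartheta}$, and leaves the diagonal unchanged. Applied on $[-L,L]$, this rotation multiplies $\Gamma_2$ by $e^{i\vartheta}$. Hence $\E\Gamma_2=0$.

Let $X_*=\min(X,X')$, $P=\cM(L,X_*)$ and $z=\cM_{12}(X_*,-L)/\cM_{22}(X_*,-L)$. Then
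\[
\Gamma(X,X')=\one_{X\ge X'}\cM(X,X')\be_1-\frac{\cM_{21}(L,X')}{P_{22}+zP_{21}}\,\cM(X,X_*)\begin{pmatrix}z\\1\end{pmatrix}.
\]
By \eqref{eq:su}, we have $|z|<1$, and this expression is holomorphic in $z$ on the unit disc. The law of $z$ is rotation invariant, and $z$ is independent of the other factors. By the mean value property, we may set $z=0$ in the expectation. For $X<X'$, this gives $\E\Gamma_1=0$.

For $X\ge X'$, write $P=P'Q$ with $Q=\cM(X,X')$ and $P'=\cM(L,X)$. Since $\det Q=1$, the value of $\Gamma_1$ at $z=0$ is
\[
Q_{11}-\frac{Q_{12}P_{21}}{P_{22}}=\frac1{Q_{22}+z'Q_{12}},\qquad z'=\frac{P'_{21}}{P'_{22}} .
\]
The same argument applies to $z'$, so $\E\Gamma_1=\E[1/Q_{22}]$. Since $\langle\tilde B,\tilde B\rangle=0$, It\^o's formula gives
\[
d\frac1{Q_{22}}=-\frac{\nu\lambda^2}{Q_{22}}\,dX+i\lambda\frac{Q_{12}}{Q_{22}^2}\,d\tilde B .
\]
The last integrand is bounded, hence $\E[1/Q_{22}]=e^{-\nu\lambda^2(X-X')}$.
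\end{proof}

Duhamel's formula for \eqref{eq:linlimit} reads, for $X\ge0$,
\[
\hat{\tilde A}(X,\lambda)=e^{i\mu\lambda^3X/24}\int_{X'\le X}e^{-\nu\lambda^2(X-X')}\,\pi(dX').
\]
With \eqref{eq:c} and Lemma~\ref{lem:mean}, this gives $\E c(X)=0$ for all $X$. Proposition~\ref{prop:indep} is proved.

\section{Uniform convergence for the linear chain}\label{sec:uniform}

Let $\chi\in C_c^\infty(\R;[0,1])$ be equal to one near $0$. For fixed $N$, and for $s=1,2$, set
\[
h^s_n(\theta)=\frac1{2\pi}\int\chi(\lambda/N)\,c^s_n(\lambda)\,e^{-i\lambda\theta}\,d\lambda .
\]

\begin{lemma}\label{lem:coda}
We have $\E\max_{|n|\le J}\|h^s_n\|_{L^\infty}\to0$.
\end{lemma}

\begin{proof}
First let $n=n(\eps)$ be such that $X_n$ converges, and set $d(\lambda)=\chi(\lambda/N)c_n^s(\lambda)$. By Plancherel's formula,
\[
\E\|h_n^s\|_{L^4}^4=\frac1{(2\pi)^3}\int_{\R^3}\E\Big[d(\lambda_1)\,d(\lambda_2)\,\overline{d(\lambda_3)}\;\overline{d(\lambda_1+\lambda_2-\lambda_3)}\Big]\,d\lambda_1d\lambda_2d\lambda_3 .
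\]
For almost every $(\lambda_1,\lambda_2,\lambda_3)$, the four frequencies are nonzero and have distinct absolute values. The integrand then tends to zero by Proposition~\ref{prop:indep}, the uniform integrability being given by Lemma~\ref{lem:moments}. That lemma also allows dominated convergence, so $\E\|h^s_n\|_{L^4}^4\to0$. As $h^s_n$ has its spectrum in a fixed compact set, $\|h^s_n\|_{L^\infty}\le C_N\|h_n^s\|_{L^4}$.

Now take a finite grid of mesh $\varrho$ in $[-L,L]$. Let $\operatorname{osc}_\varrho(\lambda)$ be the supremum of $|c_n(\lambda)-c_{n'}(\lambda)|$ over $|X_n-X_{n'}|\le2\varrho$. The maximum of $\|h^s_n\|_{L^\infty}$ over all $n$ exceeds its maximum over the grid by at most $\int\chi(\lambda/N)\operatorname{osc}_\varrho(\lambda)\,d\lambda$. For $\lambda\ne0$, tightness and Lemma~\ref{lem:moments} give $\lim_{\varrho\to0}\limsup_{\eps\to0}\E\operatorname{osc}_\varrho(\lambda)=0$. Since $\E\operatorname{osc}_\varrho(\lambda)$ is bounded on the support of $\chi(\cdot/N)$, Fatou's lemma concludes.
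\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Apply the Fourier multiplier $\chi(\omega/(\eps N))$ to $u_n$ and the multiplier $\chi(\lambda/N)$ to $\tilde A$. On $\Omega_\Lambda$, this changes both functions by at most $C_\Lambda/N$, by Lemma~\ref{lem:pathwise}(c) and the boundedness of $\partial_\theta\tilde A$. Thus \eqref{eq:decomp} gives, for all $t$ and $|n|\le J$,
\[
\big|u_n(t)-\Psi_n\tilde A\big(X_n^+,\eps(t-\tau_n)\big)\big|\le\frac{C_\Lambda}N+\|h_n^1\|_{L^\infty}+\|h_n^2\|_{L^\infty}.
\]
Let $\eps\to0$, then $N\to\infty$, then $\Lambda\to\infty$. The supremum of the left-hand side is $\oP(1)$.

It remains to remove $\Psi_n$ when $t\ge0$. If $\eps n/2\ge-K-1$, then $\Psi_n=1+o(1)$. With probability tending to one, all the other sites satisfy $\eps\tau_n\le-K$, because $\tau$ is increasing and $\zeta_n=\oP(1)$ for $|n|\le C/\eps$. At those sites, $\tilde A(X_n^+,\eps(t-\tau_n))=G(\eps(t-\tau_n))=0$. Lemma~\ref{lem:loc} and Section~\ref{sec:reduction} complete the proof.
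\end{proof}

\section{Convergence of the nonlinear chain}\label{sec:nonlinear}

We return to the original coefficients. Fix $\kappa\in(0,1)$. In this section the constants $C$ do not depend on $\kappa$, while the terms $\oP$ and $\OP$ may.

\subsection{The approximate solution}

Choose $G^\pm\in C_c^\infty(\R)$ with $\|G^\pm-A_0^\pm\|_{L^2}\le\kappa$. Let $\bar A^\pm$ solve \eqref{eq:limit} with data $G^\pm$. Choose $F^\pm\in C_c^\infty((0,T)\times\R)$ close to $\partial_\theta(\bar A^\pm)^2$ in $L^1(0,T;H^2)$. The corresponding solutions $\tilde A^\pm$ of \eqref{eq:linlimit} are then close to $\bar A^\pm$ in $C([0,T];H^2)$. By Lemma~\ref{lem:pde}, we can arrange that
\begin{equation}\label{eq:choice}
\sup_{X\le T}\|\tilde A^\pm-A^\pm\|_{L^2}\le C\kappa,\quad\int_0^T\|\partial_\theta\tilde A^\pm\|_{L^\infty}dX\le C,\quad\int_0^T\|F^\pm-\partial_\theta(\tilde A^\pm)^2\|_{H^1}dX\le\kappa .
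\end{equation}

Let $u^+$ be the solution of Section~\ref{sec:linear} associated with $(G^+,F^+)$. Let $\check u$ be the one associated with $(G^-,F^-)$ and with the reflected coefficients $(w_{-n},\gamma_{-n})$, which have the same law as $(w_n,\gamma_n)$. Set
\[
u_n=u_n^++(-1)^{n+1}\check u_{-n},\qquad u_n'=\dot u_n/\eps .
\]
This function solves \eqref{eq:lin}, and for $t\ge0$ its source $f$ vanishes at even sites.

Below, a function with superscript $\pm$ is evaluated at $(\delta t,\theta_n^\pm(t))$, and all estimates are uniform in $0\le t\le T/\delta$. Proposition~\ref{prop:linear} and Lemma~\ref{lem:pathwise}(b) give
\begin{gather}
\big\|u-\tilde A^+-(-1)^{n+1}\tilde A^-\big\|_{\ell^\infty}+\big\|u'-\partial_\theta\tilde A^+-(-1)^{n+1}\partial_\theta\tilde A^-\big\|_{\ell^\infty}=\oP(1),\label{eq:sup}\\
\|u\|_{\ell^2}+\|u'\|_{\ell^2}=\OP(\eps^{-1/2}).\label{eq:l2}
\end{gather}
At each time the source lives on $O(1/\eps)$ sites, so Lemma~\ref{lem:loc} gives
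\begin{equation}\label{eq:f}
\big\|f-\delta\gamma_n(F^++F^-)\big\|_{\ell^2}=\delta\,\oP(\eps^{-1/2}).
\end{equation}

Define $(r^a,p^a)$ by $p_j^a=-\alpha u_{2j}$ and $V_j'(r_j^a)=\alpha u_{2j+1}$. For $t\ge0$, this pair satisfies the second equation of \eqref{eq:chain} exactly. The residual of the first one is $\rho_j=\dot r^a_j-(p^a_{j+1}-p^a_j)$.

\begin{lemma}\label{lem:residual}
We have
\[
\int_0^{T/\delta}\|\dot r^a\|_{\ell^\infty}\,dt\le C+\oP(1),\qquad\frac{\sqrt\eps}\alpha\int_0^{T/\delta}\|\rho\|_{\ell^2}\,dt\le C\kappa+\oP(1).
\]
\end{lemma}

\begin{proof}
We have $|\dot r^a_j|\le C\alpha\eps|u'_{2j+1}|\le C\delta|u'_{2j+1}|$. The first bound thus follows from \eqref{eq:sup} and \eqref{eq:choice}.

The derivative of $(V_j')^{-1}$ at $s$ is $w_{2j+1}-2\frac\delta{\alpha\eps}\beta_js+O(s^2)$. With $n=2j+1$, equation \eqref{eq:lin} therefore gives
\[
\rho_j=\alpha f_n-2\alpha\delta\gamma_nu_nu_n'+O\big(\alpha^2\delta\,u_n^2|u_n'|\big).
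\]
By \eqref{eq:sup} and \eqref{eq:l2}, the last term is $\alpha\delta\,\oP(\eps^{-1/2})$ in $\ell^2$.

Let $\mathsf a=\tilde A^++\tilde A^-$ and $\mathsf a'=\partial_\theta\tilde A^++\partial_\theta\tilde A^-$. We use the sampling inequality $\eps\sum_n|H(\theta+\eps n/2)|^2\le C\|H\|_{H^1}^2$. On odd sites, \eqref{eq:sup} and \eqref{eq:l2} give
\[
\|uu'-\mathsf a\mathsf a'\|_{\ell^2}\le\|u-\mathsf a\|_{\ell^\infty}\|u'\|_{\ell^2}+\|\mathsf a\|_{\ell^2}\|u'-\mathsf a'\|_{\ell^\infty}=\oP(\eps^{-1/2}).
\]
This is where the uniform smallness of the coda is used.

The cross terms $\tilde A^\pm\partial_\theta\tilde A^\mp$ of $\mathsf a\mathsf a'$ are always $\OP(\eps^{-1/2})$ in $\ell^2$. Since $\theta_n^++\theta_n^-=2\eps t+\OP(1)$, at every site one of the two arguments is large once $\delta t\ge(\delta/\eps)^{1/2}$. From that time on, the cross terms are $\oP(\eps^{-1/2})$. Together with \eqref{eq:f} and the sampling inequality, this yields
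\[
\frac{\sqrt\eps}\alpha\int_0^{T/\delta}\|\rho\|_{\ell^2}\,dt\le C\sum_\pm\int_0^T\|F^\pm-\partial_\theta(\tilde A^\pm)^2\|_{H^1}\,dX+\oP(1),
\]
and \eqref{eq:choice} concludes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Consider the relative energy
\[
\cE=\sum_j\Big(\tfrac12m_j(p_j-p_j^a)^2+V_j(r_j)-V_j(r_j^a)-V_j'(r_j^a)(r_j-r_j^a)\Big).
\]
By Assumption~\ref{hyp:bounds}, it is comparable to $\sum_jm_j|p_j-p_j^a|^2+|V_j'(r_j)-V_j'(r_j^a)|^2$. A summation by parts gives
\[
\dot\cE=\sum_j\dot r^a_j\Big(V_j'(r_j)-V_j'(r_j^a)-V_j''(r_j^a)(r_j-r_j^a)\Big)-\sum_j\big(V_j'(r_j)-V_j'(r_j^a)\big)\rho_j .
\]
Hence $\dot\cE\le C\|\dot r^a\|_{\ell^\infty}\cE+C\|\rho\|_{\ell^2}\cE^{1/2}$. By Gronwall's lemma and Lemma~\ref{lem:residual}, with probability tending to one,
\begin{equation}\label{eq:gronwall}
\frac{\sqrt\eps}\alpha\sup_{0\le t\le T/\delta}\cE(t)^{1/2}\le C\Big(\frac{\sqrt\eps}\alpha\cE(0)^{1/2}+\kappa\Big).
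\end{equation}

We now estimate $\cE(0)$. Let $u^0_{2j}=-p_j(0)/\alpha$, $u^0_{2j+1}=V_j'(r_j(0))/\alpha$ and $G_n=G^+(-\eps n/2)+(-1)^{n+1}G^-(\eps n/2)$. Then
\[
\frac\eps{\alpha^2}\cE(0)\le C\eps\sum_nw_n|u_n^0-G_n|^2+C\eps\sum_nw_n|G_n-u_n(0)|^2 .
\]
Since $u^0$ is deterministic and $\E w_n=1$, the first term has mean at most $C\kappa^2+o(1)$. In the second term, the sites $|n|\le R/\eps$ contribute $\oP(1)$ for each fixed $R$, by \eqref{eq:sup}. For $R$ large enough, the contribution of the other sites has mean $o(1)$, by Lemma~\ref{lem:pathwise}(a).

By Markov's inequality, the left-hand side of \eqref{eq:gronwall} is thus at most $C\sqrt\kappa$ with probability at least $1-C\kappa-o(1)$. On that event, for all $X\le T$, the pair $(S^\eps,-P^\eps)$ is within $C\sqrt\kappa$ in $L^2(\R)$ of the step function with values $(u_{2j+1},u_{2j})$. By \eqref{eq:sup} and the uniform continuity of $\tilde A^\pm$, this step function is within $\oP(1)$ in $L^\infty(\R)$ of $(\tilde A^++\tilde A^-,\tilde A^+-\tilde A^-)$, evaluated at the arguments appearing in \eqref{eq:main}. By \eqref{eq:choice}, replacing $\tilde A^\pm$ by $A^\pm$ costs at most $C\kappa$ in $L^2(\R)$. The norm $\|\cdot\|_{\rm ul}$ is bounded by both the $L^2$ and the $L^\infty$ norms, and $\kappa$ is arbitrary. This proves \eqref{eq:main}.\qed

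\subsection{Proof of Corollary~\ref{cor:shock}}

For fixed $R\ge1$, apply Theorem~\ref{thm:main} with $\alpha=\eps$, $\delta=\eps^2$ and the data $R(S_0,P_0)$. The limit profiles are $Ra_R^\pm(RX,\theta)$, where $a_R^\pm$ solves
\[
\partial_Xa=\frac\beta2\partial_\theta(a^2)+\frac\nu R\,\partial_\theta^2a,\qquad a(0)=A_0^\pm .
\]
By the vanishing viscosity theorem \cite{Kru}, $a^\pm_R$ is uniformly bounded and converges in $C([0,T];L^1)$ to the entropy solution as $R\to\infty$. It thus also converges in $C([0,T];L^2)$. Moreover, $\sup_{X\le T/R}|\zeta_\pm^\eps(X)|$ tends to zero in probability when $\eps\to0$ and then $R\to\infty$, and translations act continuously on $L^2$.

Let $\mathrm{err}(\eps,R)$ be the error in the statement of the corollary when $R_\eps=R$. We have shown that
\[
\lim_{R\to\infty}\ \limsup_{\eps\to0}\ \E\min\big(1,\mathrm{err}(\eps,R)\big)=0 .
\]
A diagonal argument provides $R_\eps$.\qed

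\end{document}
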